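\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Capa}{Cap}
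\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Lipbs}{\Lip_{\mathrm{bs}}}

\begin{document}

\title[Constancy in codimension one on $\RCD(K,\infty)$ spaces]
{Constancy of the dimension in codimension one without an upper dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the assumption $N<\infty$ from the theorem of Bru\`e, Pasqualetto and Semola on the constancy of the dimension in codimension one. We first prove that, on any $\RCD(K,\infty)$ space, the tangent module over the boundary of a set of finite perimeter has the same dimension $n\in\{1,2,\dots,\infty\}$ as the ambient tangent module. We then show that, if $n$ is finite, the perimeter is concentrated on an $(n-1)$-rectifiable set of points at which the space blows up to $\R^n$ and the set blows up to a half-space. Neither doubling nor local compactness is assumed.
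\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By De Giorgi's theorem, the perimeter measure of a set of finite perimeter $E\subset\R^n$ lives on an $(n-1)$-rectifiable set, at whose points $E$ blows up to a half-space. This was extended to $\RCD(K,N)$ spaces with $N<\infty$ in \cite{ABS19,BPS19}, where the dimension of the half-space was allowed to depend on the point. Such a space has an essential dimension $n$: the set $\mathcal R_n$ of points whose only tangent is $\R^n$ has full measure, see \cite{BS20} and, for Ricci limits, \cite{CN12}. This fact alone says nothing about perimeter measures, which are singular with respect to the reference measure. Their behaviour was determined by Bru\`e, Pasqualetto and Semola.

\begin{theorem}[{\cite[Section 3]{BPS21}}]\label{thm:old}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$ and essential dimension $n$. Then $|Df|$ is concentrated on $\mathcal R_n$ for every $f\in\BV(X)$. If $E$ has finite perimeter, then $E$ blows up to a half-space of $\R^n$ at $|D\chi_E|$-a.e.\ point, and the tangent module over its boundary has dimension $n$.
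\end{theorem}

Two refinements have appeared since. In \cite{ABP22} the set $\mathcal R_n$ was replaced by its subset where the $n$-density is positive and finite. Recently Ren \cite{Ren26} proved that $\mathcal R_k$ is empty for $k\neq n$.

All these results require $N<\infty$. Theorem \ref{thm:old} rests on the continuity of tangent cones along geodesics \cite{Deng20}, and \cite{Ren26} on Gaussian heat kernel bounds and the dimensional Bochner inequality. For $N=\infty$, Brena and Gigli \cite{BG22} constructed the unit normal of a set of finite perimeter and proved the Gauss--Green formula. Brena and Gennaioli \cite{BGe26} showed that an $n$-rectifiable $\RCD(K,\infty)$ space with reference measure $\haus^n$ is $\RCD(K,n)$, so that Theorem \ref{thm:old} applies to it. The purpose of this note is to treat arbitrary $\RCD(K,\infty)$ spaces. This class contains the limits of manifolds with a lower Ricci bound and unbounded dimension.

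\subsection*{Constancy of the dimension along boundaries}

If a measure $\mu$ vanishes on sets of zero capacity, we denote by $L^0_\mu(TX)$ the quotient of the capacitary tangent module of \cite{DGP21} by $\mu$-a.e.\ equality. For $\mu=\meas$ this is the usual tangent module. For $\mu=|D\chi_E|$ it is the tangent module over the boundary of $E$ used in \cite{BPS19,BPS21,BG22}.

\begin{theorem}\label{thm:main}
Let $(X,\dist,\meas)$ be an $\RCD(K,\infty)$ space which is not a point. There is $n\in\{1,2,\dots,\infty\}$ such that $L^0_\meas(TX)$ has constant dimension $n$ and, for every $f\in\BV(X)$, the module $L^0_{|Df|}(TX)$ has constant dimension $n$.
\end{theorem}

We call $n$ the \emph{dimension} of $X$. The assertion about $\meas$ is a preliminary step, whose proof is included; our concern is the assertion about $|Df|$.

\subsection*{Blow-ups and rectifiability in finite dimension}

Finiteness of $n$ does not imply an $\RCD(K',N)$ condition with $N<\infty$, or even local doubling, as $([0,1],e^{-1/x}\di x)$ shows. We therefore take tangents in the pointed measured Gromov (pmG) sense of \cite{GMS15}, which for $N<\infty$ is equivalent to the usual one. Let $\mathcal R_n$ be the set of points $x$ such that
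\[
\big(X,r^{-1}\dist,\meas(B_r(x))^{-1}\meas,x\big)\longrightarrow\big(\R^n,\dist_{eucl},\omega_n^{-1}\Leb^n,0\big)\qquad\text{as }r\downarrow0\,.
\]
Let $\mathcal F_nE$ be the set of those $x\in\mathcal R_n$ for which every sequence $r_i\downarrow0$ has a subsequence along which $\meas(B_{r_i}(x))^{-1}\meas\res E$ converges weakly to the restriction of $\omega_n^{-1}\Leb^n$ to a half-space with $0$ on its boundary.

\begin{theorem}\label{thm:finite}
Let $(X,\dist,\meas)$ be an $\RCD(K,\infty)$ space of dimension $n<\infty$.
\begin{itemize}
\item[i)] For every $f\in\BV(X)$, the measure $|Df|$ is concentrated on $\mathcal R_n$.
\item[ii)] If $\chi_E\in\BV(X)$, there are a countably $(n-1)$-rectifiable Borel set $\Sigma\subset\mathcal F_nE$ and a Borel function $\vartheta\geq0$ such that $|D\chi_E|=\vartheta\haus^{n-1}\res\Sigma$.
\end{itemize}
\end{theorem}

Both theorems extend to sets of locally finite perimeter by intersecting with balls. Together they contain Theorem \ref{thm:old}, and their proofs do not use \cite{Deng20}.

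Theorem \ref{thm:main} does not extend to all measures which vanish on sets of zero capacity. As observed in \cite{BPS21}, the capacitary tangent module of $[0,1]$ vanishes at the endpoints. It is natural to expect that, outside a set of zero capacity, the dimension drops by at most one. We do not prove this, even for $N<\infty$.

\subsection*{Strategy of the proof}

We replace balls by heat kernels. The basic estimate, Proposition \ref{prop:flow}, says that the gradient flow of a test function, run for time $s$, maps heat kernels to heat kernels up to an error of order $s$ in total variation. The bound depends neither on the heat time $t$ nor on the dimension. We apply it to a function $w_t(x)$ which measures how far the diffusion started at $x$ is, at time scale $t$, from having a $k$-dimensional Brownian motion as a factor. The derivatives of $w_t$ along test gradients are bounded in $L^2$ uniformly in $t$, so its smallness passes from $\meas$-typical points to the layer around a boundary. If the dimension dropped on the boundary, then the two sides of that layer would violate the Poincar\'e inequality for the heat kernel.

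Several ingredients are borrowed. The use of Sobolev flows to compare dimensions is due to Bru\`e and Semola \cite{BS20}. The interpolation formula for the commutator in Section \ref{sec:flow} is that of Ambrosio and Trevisan \cite{AT14}. The link between equality in a Poincar\'e inequality and splitting is familiar from \cite{GKKO20}, and truncations of $P_t\chi_E$ appear in \cite{BGe26}. Lemma \ref{lem:spread} is an analogue of Bamler's concentration bound for Ricci flows \cite{Bam20}. The push-forward argument at the end of the paper follows the idea of \cite{GP21}.

\section{Preliminaries}

Throughout, $(X,\dist,\meas)$ is an $\RCD(K,\infty)$ space with more than one point, and $\meas$ has full support and is finite on bounded sets. After scaling we may take $K=-1$. All heat times are at most $2$. Unless otherwise stated, $C$ is a universal constant. We write $\Lipbs(X)$ for the Lipschitz functions with bounded support.

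\subsection{Calculus and heat flow}

We use the second order calculus of \cite{Gigli18}; tensors carry the Hilbert--Schmidt norm. For $f\in D(\Delta)$,
\begin{equation}\label{eq:kato}
|\nabla|\nabla f||\le|\Hess f|\,,\qquad \|\Hess f\|_2\le C(\|f\|_2+\|\Delta f\|_2)\,.
\end{equation}
If $f,g\in D(\Delta)$ are Lipschitz, then $\nabla f\cdot\nabla g\in H^{1,2}$, with differential $\Hess f(\nabla g,\cdot)+\Hess g(\nabla f,\cdot)$. The class of test functions
\[
\mathcal T:=\{g\in D(\Delta)\cap L^\infty:\ g\text{ is Lipschitz},\ \Delta g\in H^{1,2}\cap L^\infty\}
\]
is dense in $D(\Delta)$ for the graph norm. We fix a countable dense subset $\mathcal G\subset\mathcal T$.

The following facts can be found in \cite{AGS14,AGMR15,Savare14,Gigli18}. For every $x\in X$ and $t>0$ the heat kernel $\hk_t^x=p_t(x,\cdot)\meas$ is a probability measure, and $\hk^x_t\rightharpoonup\delta_x$ as $t\downarrow0$. We always use the everywhere defined version $P_t\varphi(x)=\int\varphi\di\hk_t^x$. It is Lipschitz if $\varphi$ is bounded, and lower semicontinuous if $\varphi\geq0$. Moreover,
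\begin{equation}\label{eq:reverse}
|\nabla P_t\varphi|^2\le Ct^{-1}P_t(\varphi^2)\,,\qquad|\nabla P_t\varphi|\le e^tP_t|\nabla\varphi|\,.
\end{equation}
Let $\Var_t^x$ and $\Cov_t^x$ denote variance and covariance under $\hk_t^x$. For $\varphi,\psi\in L^2\cap L^\infty$,
\begin{equation}\label{eq:cov}
\Cov_t^x(\varphi,\psi)=2\int_0^tP_s(\nabla P_{t-s}\varphi\cdot\nabla P_{t-s}\psi)(x)\di s\,.
\end{equation}
If $\varphi$ is Lipschitz or belongs to $H^{1,2}\cap L^\infty$, this yields the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\Var_t^x\varphi\le CtP_t|\nabla\varphi|^2(x)\,.
\end{equation}
For $\varphi\in L^2\cap L^\infty$ and $0<a<b<T$, the Bochner inequality with Hessian term gives
\begin{equation}\label{eq:bochner}
e^{2a}P_a|\nabla P_{T-a}\varphi|^2+2\int_a^bP_s|\Hess P_{T-s}\varphi|^2\di s\le e^{2b}P_b|\nabla P_{T-b}\varphi|^2\,.
\end{equation}
This holds at every point: apply $P_{a/2}$ to the a.e.\ inequality with $a,b,T$ decreased by $a/2$. Finally, the dimension-free Harnack inequality \cite{Li16} gives
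\begin{equation}\label{eq:harnack}
\hk_t^x(B)^2\le e^{C\dist^2(x,y)/t}\,\hk_t^y(B)\qquad\text{for every Borel set }B\,.
\end{equation}

\begin{lemma}\label{lem:tensor}
Let $\rho_1,\dots,\rho_l\in L^2$ satisfy $\rho_i\rho_j=0$ for $i\ne j$, and let $V_1,\dots,V_l$ be vector fields with $|V_i|\le1$. Then
\[
\Big|\sum_i\nabla P_s\rho_i\otimes V_i\Big|^2\le\frac Cs\,P_s\Big(\sum_i\rho_i^2\Big)\qquad\meas\text{-a.e.}
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:reverse} to the rational linear combinations of the $\rho_i$. This shows that the matrix $(\nabla P_s\rho_i\cdot\nabla P_s\rho_j)$ is a.e.\ bounded above by $Cs^{-1}\mathrm{diag}(P_s\rho_i^2)$. Now pair both matrices with the nonnegative matrix $(V_i\cdot V_j)$.
\end{proof}

\subsection{Capacity and rank}

We denote by $\Capa$ the $2$-capacity, and ``q.e.'' means outside a set of zero capacity. Sobolev functions are identified with their quasi-continuous representatives. An a.e.\ inequality between such functions on an open set holds q.e.\ on it, and convergence in $H^{1,2}$ implies q.e.\ convergence of a subsequence, see \cite{MR92,DGP21}. If $u=(u_1,\dots,u_k)$ has Lipschitz components in $D(\Delta)$, the Gram matrix $G_u:=(\nabla u_a\cdot\nabla u_b)_{a,b}$ is thus defined q.e.

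\begin{definition}
The \emph{rank} of $x\in X$ is
\[
\rk(x):=\sup\{k:\ \det G_u(x)\neq0\text{ for some }u\in\mathcal G^k\}\in\{0,1,\dots,\infty\}\,.
\]
For an integer $k\geq1$ we set $A_k:=\{\rk<k\}$.
\end{definition}

If $g_i\to g$ in $D(\Delta)$, then $|\nabla(g_i-g)|\to0$ in $H^{1,2}$ by \eqref{eq:kato}, hence q.e.\ along a subsequence. This has two consequences. First,
\begin{equation}\label{eq:rank}
\det G_u=0\quad\text{q.e.\ on }A_k\,,\qquad\text{for every Lipschitz }u\in D(\Delta)^k\,.
\end{equation}
Second, the gradients of the elements of $\mathcal G$ generate $L^0_\mu(TX)$ whenever $\mu\ll\Capa$. Since linear independence is detected by Gram matrices, the local dimension of $L^0_\mu(TX)$ equals $\rk$ at $\mu$-a.e.\ point.

The next lemma is standard potential theory.

\begin{lemma}\label{lem:quasi}
Let $w\in H^{1,2}$, $0\le F\in L^1$ and $\eta>0$. There is an open set $O$ with $\Capa(O)<\eta$ such that $w$ is continuous on $X\setminus O$ and
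\[
P_t|w-w(x)|(x)+\int_0^tP_sF(x)\di s\longrightarrow0\quad\text{as }t\downarrow0\,,\ \text{uniformly in }x\in X\setminus O\,.
\]
\end{lemma}

\begin{proof}
If $w\in\mathcal T$ and $F$ is bounded, the convergence is uniform on $X$, by \eqref{eq:poincare} and $|P_tw-w|\le t\|\Delta w\|_\infty$. The general case follows by a rapidly convergent approximation from the estimates
\[
\Capa\Big(\Big\{|w|+\sup_{t\le1}P_t|w|>\lambda\Big\}\Big)\le\frac{C\|w\|^2_{H^{1,2}}}{\lambda^2}\,,\qquad
\Capa\Big(\Big\{\int_0^1P_sF\di s>\lambda\Big\}\Big)\le\frac{C\|F\|_1}{\lambda}\,.
\]
For the first one, the element $v$ of least $H^{1,2}$ norm in $\{v\geq|w|\}$ satisfies $P_tv\le e^tv$. For the second one, we may assume $F$ bounded by monotone convergence. Testing the equation for $U:=(1-\Delta)^{-1}F$ with $\min\{U,\lambda\}$ then gives $\|\min\{U,\lambda\}\|^2_{H^{1,2}}\le\lambda\|F\|_1$.
\end{proof}

\subsection{Sets of finite perimeter}

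The space $\BV(X)\subset L^1$ and the total variation are defined by relaxation, as in \cite{BPS21}, and the coarea formula holds. We use the following results from \cite{BG22}. For $f\in\BV(X)$ one has $|Df|\ll\Capa$, and $|\nabla P_tf|\le e^tP_t|Df|$ if $f$ is bounded. If $\chi_E\in\BV(X)$, there is $\nu_E\in L^0_{|D\chi_E|}(TX)$ with $|\nu_E|=1$ such that
\begin{equation}\label{eq:GG}
\int_E\dive(h\nabla g)\di\meas=-\int h\,\nabla g\cdot\nu_E\di|D\chi_E|
\end{equation}
for all $g\in\mathcal T$ and all $h\in H^{1,2}\cap L^\infty$ with bounded support.

For a finite measure $\sigma\geq0$ we identify $P_t\sigma$ with its density. We define it at every point as $P_s(P_{t-s}\sigma)$, which does not depend on $s\in(0,t)$.

\begin{lemma}\label{lem:twosides}
Let $\chi_E\in\BV(X)$, and let $W\in H^{1,2}$ take values in $[0,1]$ and vanish outside a set of finite measure. Then, for every $x\in X$,
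\[
\Var_s^x\chi_E\le2P_s(1-W)(x)+C\sqrt s\,P_s|\nabla W|(x)+C\sqrt s\,P_s\big(W|D\chi_E|\big)(x)\,.
\]
\end{lemma}

\begin{proof}
Let $v:=W\chi_E$. Approximating $W$ in $H^{1,2}$ and q.e.\ by Lipschitz functions with values in $[0,1]$, we get $|Dv|\le|\nabla W|\meas+W|D\chi_E|$. Since $|\nabla P_rv|^2\le Cr^{-1/2}P_r|Dv|$, formula \eqref{eq:cov} gives $\Var_s^xv\le C\sqrt sP_s|Dv|(x)$. Finally, $\Var_s^x\chi_E\le\Var_s^xv+2P_s(1-W)(x)$.
\end{proof}

\subsection{Convergence of spaces}\label{sec:pmG}

A sequence $(X_i,\dist_i,\meas_i,x_i)$ converges in the pmG sense if, after isometric embeddings in a complete separable space, the measures converge against bounded continuous functions with bounded support, and the base points converge to a point in the support of the limit measure. By \cite[Section 3]{GMS15}, a sequence is precompact if the following hold for all $R,\eps>0$:
\begin{itemize}
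\item $\inf_i\meas_i(B_\eps(x_i))>0$ and $\sup_i\meas_i(B_R(x_i))<\infty$;
\item up to a set of measure $\eps$, the ball $B_R(x_i)$ is covered by a number of balls of radius $\eps$ which is bounded independently of $i$.
\end{itemize}
The $\RCD(K,\infty)$ condition is stable, the Cheeger energies Mosco converge, and heat kernels with converging poles converge weakly \cite{GMS15}. If $f_i\to f$ strongly in $H^{1,2}$, then $|\nabla f_i|^2\to|\nabla f|^2$ strongly in $L^1$ \cite{AH17}. Every $h\in\Lipbs$ on the limit is a strong $H^{1,2}$ limit of equibounded, equi-Lipschitz functions with equibounded supports. These are obtained by applying the heat flow for a short time and multiplying by a fixed cut-off.

\section{Heat kernels along the flow of a test function}\label{sec:flow}

Fix $g\in\mathcal T$. By \cite{AT14}, the vector fields $\pm\nabla g$ have unique regular Lagrangian flows. By uniqueness they are inverse to each other, and form a group $(F_s)_{s\in\R}$ up to null sets. The upper compression bounds for $F_{\pm s}$ give $(F_s)_\#\meas=J_s\meas$ with $|\log J_s|\le|s|\|\Delta g\|_\infty$. We write $\|\cdot\|_{TV}$ for the total variation norm of a signed measure, and set
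\[
[g]:=\|\Hess g\|_2+\|\nabla\Delta g\|_2\,.
\]

\begin{proposition}\label{prop:flow}
For every $t\in(0,1]$ there is a function $D_t\geq0$ with $\|D_t\|_2\le C[g]$ such that, for every $s>0$,
\[
\big\|\hk_t^{F_s(x)}-(F_s)_\#\hk_t^x\big\|_{TV}\le\int_0^sD_t(F_r(x))\di r\qquad\text{for $\meas$-a.e.\ }x\,.
\]
\end{proposition}

To exploit this estimate we need a notion of dimension which depends only on the heat kernels. Fix an integer $k\geq1$. Let $\pi_t^x(\di y,\di z):=\hk_t^x(\di y)\hk_t^y(\di z)$ be the joint law, at times $t$ and $2t$, of the diffusion started at $x$. Let $\gamma$ be the joint law, at times $1$ and $2$, of a standard Brownian motion in $\R^k$. For probability measures on $\R^{2k}$, let $\beta(\sigma,\sigma')$ be the supremum of $\int\phi\di(\sigma-\sigma')$ over the $1$-Lipschitz functions with $|\phi|\le1$. This distance metrizes weak convergence.

\begin{definition}
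For $x\in X$ and $t\in(0,1]$ we set
\[
w_t(x):=\inf\big\{\beta\big((\varphi\times\psi)_\#\pi_t^x,\gamma\big):\ \varphi,\psi\colon X\to\R^k\text{ Borel}\big\}\,.
\]
\end{definition}

The function $w_t$ is bounded and Lipschitz, since $\|\pi_t^x-\pi_t^y\|_{TV}\le Ct^{-1/2}\dist(x,y)$ by \eqref{eq:reverse}.

\begin{proposition}\label{prop:w}
The following hold.
\begin{itemize}
\item[i)] $\|\nabla g\cdot\nabla w_t\|_2\le C[g]$ for all $g\in\mathcal T$ and $t\in(0,1]$.
\item[ii)] $w_t(x)\to0$ as $t\downarrow0$, for $\meas$-a.e.\ $x\notin A_k$.
\item[iii)] For every $\eps>0$ there is $\delta>0$ with the following property. If $t\le\delta$ and $w_t(x)\le\delta$, there are functions $W_s$, $s\in[t/2,t]$, which are as in Lemma \ref{lem:twosides}, vanish q.e.\ on $A_k$, and satisfy
\[
\fint_{t/2}^tP_s\big(1-W_s+\sqrt t\,|\nabla W_s|\big)(x)\di s\le\eps\,.
\]
\end{itemize}
\end{proposition}

The rest of the section contains the proofs of these two propositions.

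\begin{proof}[Proof of Proposition \ref{prop:flow}]
The commutator of $\nabla g\cdot\nabla$ with $P_t$ is the bounded operator $\mathcal C$ on $L^2$ defined by
\[
\int\rho\,\mathcal C\varphi\di\meas=\int\rho\,\nabla g\cdot\nabla P_t\varphi+\varphi\dive(P_t\rho\,\nabla g)\di\meas\,.
\]
Let $D_t$ be the essential supremum of the family $\{|\mathcal C\varphi|:\varphi\in L^2,\ |\varphi|\le1\}$.

\smallskip
\emph{Step 1: the bound on $D_t$.} Given $\rho,\varphi\in L^2\cap L^\infty$, write $a=P_s\rho$, $b=P_{t-s}\varphi$ and $\Lambda(s)=\int a\nabla g\cdot\nabla b\di\meas$. Then $\int\rho\,\mathcal C\varphi\di\meas=\Lambda(0^+)-\Lambda(t^-)$. Integrating by parts,
\begin{align*}
\Lambda'(s)&=\int\Delta a\,\nabla g\cdot\nabla b+\Delta b\,\nabla g\cdot\nabla a+a\,\Delta b\,\Delta g\di\meas\\
&=\int-2\Hess g(\nabla a,\nabla b)+\Delta g\,(\nabla a\cdot\nabla b+a\Delta b)\di\meas\,.
\end{align*}
Hence
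\begin{equation}\label{eq:comm}
\int\rho\,\mathcal C\varphi\di\meas=\int_0^t\!\!\int2\Hess g(\nabla P_s\rho,\nabla P_{t-s}\varphi)+P_s\rho\,\nabla\Delta g\cdot\nabla P_{t-s}\varphi\di\meas\di s\,.
\end{equation}
Take $\varphi_1,\dots,\varphi_l\in L^2$ with $|\varphi_i|\le1$, and $0\le\rho\in L^2\cap L^\infty$. There are functions $\rho_i$, living on disjoint sets, such that $\sum_i|\rho_i|=\rho$ and $\rho\max_i|\mathcal C\varphi_i|=\sum_i\rho_i\,\mathcal C\varphi_i$. We sum \eqref{eq:comm} over the pairs $(\rho_i,\varphi_i)$. Using $|\nabla P_{t-s}\varphi_i|\le C(t-s)^{-1/2}$ and Lemma \ref{lem:tensor}, we obtain
\[
\int\rho\max_i|\mathcal C\varphi_i|\di\meas\le C\int_0^t\!\!\int\frac{|\Hess g|\sqrt{P_s\rho^2}}{\sqrt{s(t-s)}}+\frac{|\nabla\Delta g|\,P_s\rho}{\sqrt{t-s}}\di\meas\di s\le C[g]\|\rho\|_2\,.
\]
The constant does not depend on $l$, so $\|D_t\|_2\le C[g]$ by monotone convergence.

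\smallskip
\emph{Step 2: Duhamel's formula.} The operators $U_s\varphi:=\varphi\circ F_s$ form a strongly continuous group on $L^2$, whose generator agrees with $\nabla g\cdot\nabla$ on $H^{1,2}$. The functions $(J_s-1)/s$ are bounded in $L^\infty$ as $s\to0$. Testing with $\Lipbs(X)$ shows that they converge weakly$^*$ to $-\Delta g$. Thus, for $\eta\in H^{1,2}$ and $\varphi\in L^2$,
\[
\int\eta\,\frac{U_s\varphi-\varphi}s\di\meas=\int\frac{\eta-U_s\eta}s\,U_s\varphi+\eta\varphi\,\frac{J_s-1}s\di\meas\longrightarrow-\int\varphi\dive(\eta\nabla g)\di\meas\,.
\]
Since $P_{t/2}$ maps $L^2$ boundedly into $H^{1,2}$, both $r\mapsto U_rP_{t/2}$ and $r\mapsto P_{t/2}U_r$ are strongly $C^1$. Differentiating $r\mapsto U_rP_tU_{s-r}\varphi$ gives
\[
U_sP_t\varphi-P_tU_s\varphi=\int_0^sU_r\,\mathcal C\,U_{s-r}\varphi\di r\,.
\]
The left-hand side at $x$ is the integral of $\varphi$ against $\hk_t^{F_s(x)}-(F_s)_\#\hk_t^x$. If $|\varphi|\le1$, the right-hand side is bounded a.e.\ by $\int_0^sU_rD_t\di r$. We conclude by letting $\varphi$ run through a countable subset of $\Lipbs(X)$ which is norming for $\|\cdot\|_{TV}$.
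\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:w}]
i) Let $\tau_s(x):=\|\hk_t^{F_s(x)}-(F_s)_\#\hk_t^x\|_{TV}$. Changing one transition kernel at a time, we find
\[
\big\|\pi_t^{F_s(x)}-(F_s\times F_s)_\#\pi_t^x\big\|_{TV}\le\tau_s(x)+P_t\tau_s(x)\,.
\]
If $(\varphi,\psi)$ is a competitor for $w_t(F_s(x))$, we use $(\varphi\circ F_s,\psi\circ F_s)$ as a competitor for $w_t(x)$. This gives $w_t-w_t\circ F_s\le\tau_s+P_t\tau_s$. Dividing by $s$ and letting $s\downarrow0$, Proposition \ref{prop:flow} yields $-\nabla g\cdot\nabla w_t\le D_t+P_tD_t$ a.e. The same argument applies to $-g$.

\smallskip
ii) By Lemma \ref{lem:quasi} and a linear change of the components, for $\meas$-a.e.\ $x\notin A_k$ there is $u\in\mathcal T^k$ such that $P_s|G_u-I|(x)\to0$ as $s\downarrow0$. We take $\varphi=\psi=(u-u(x))/\sqrt{2t}$, and set $e_\xi:=e^{i\xi\cdot\varphi}$ for $\xi\in\R^k$. By the chain rule,
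\[
\Delta e_\xi=-\frac{|\xi|^2}{2t}e_\xi+R_\xi\,,\qquad|R_\xi|\le C(\xi,u)\big(t^{-1}|G_u-I|+t^{-1/2}\big)\,.
\]
Hence $|P_te_\xi-e^{-|\xi|^2/2}e_\xi|\le\int_0^tP_s|R_\xi|\di s$ everywhere, and $\int_0^{2t}P_s|R_\xi|(x)\di s\to0$ as $t\downarrow0$. Using this for $\xi$ and then for $\xi+\eta$, we get
\[
\int e_\eta(y)e_\xi(z)\di\pi_t^x(y,z)=P_t(e_\eta P_te_\xi)(x)\longrightarrow e^{-|\xi|^2/2-|\xi+\eta|^2/2}\,.
\]
The limit is the characteristic function of $\gamma$, so $w_t(x)\to0$.

\smallskip
iii) It suffices to consider a sequence of pairs $(x,t)$ along which $t\to0$ and $w_t(x)\to0$, and to find functions $W_s$ for which the average in the statement tends to zero. We omit the index of the sequence.

Choose $\varphi,\psi$ with $(\varphi\times\psi)_\#\pi_t^x\rightharpoonup\gamma$. We truncate them at slowly diverging heights, and set them equal to zero outside sufficiently large balls. Then they belong to $L^2\cap L^\infty$, and the moments of order at most two converge as well. Let
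\[
u_s:=\sqrt{2t}\,P_{2t-s}\psi\,,\qquad0<s<2t\,.
\]
Fix a unit vector $\xi\in\R^k$, and put $e(\sigma):=P_{\sigma t}|\nabla(\xi\cdot u_{\sigma t})|^2(x)$ for $\sigma\in(0,2)$. By \eqref{eq:cov} and the Cauchy--Schwarz inequality,
\begin{align*}
\int_0^2e\di\sigma&=\Var_{2t}^x(\xi\cdot\psi)\longrightarrow2\,,\\
\int_0^1e\di\sigma&=\Var_t^x(\xi\cdot P_t\psi)\geq\frac{\Cov_t^x(\xi\cdot\varphi,\xi\cdot P_t\psi)^2}{\Var_t^x(\xi\cdot\varphi)}\longrightarrow1\,.
\end{align*}
By \eqref{eq:bochner}, the function $\exp(2\sigma t)e(\sigma)$ is nondecreasing. Any subsequential limit is therefore a nondecreasing function whose integral is at most $2$ on $(0,2)$ and at least $1$ on $(0,1)$. Such a function is identically $1$. Hence $e\to1$ uniformly on $[1/2,1]$. A second use of \eqref{eq:bochner}, with $\xi$ ranging over a basis, gives
\begin{equation}\label{eq:smallhess}
\fint_{t/2}^tt\,P_s|\Hess u_s|^2(x)\di s\longrightarrow0\,.
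\end{equation}
By \eqref{eq:kato} and \eqref{eq:poincare}, the average in $s$ of $\Var_s^x|\nabla(\xi\cdot u_s)|$ tends to zero. Together with $e\to1$ and polarization, this gives
\begin{equation}\label{eq:smallgram}
\fint_{t/2}^tP_s|G_{u_s}-I|(x)\di s\longrightarrow0\,.
\end{equation}
Set $W_s:=(1-2|G_{u_s}-I|)^+$. This function belongs to $H^{1,2}$ and vanishes outside a set of finite measure. It also vanishes where $G_{u_s}$ is singular, hence q.e.\ on $A_k$ by \eqref{eq:rank}. Since $|\nabla W_s|\le C(k)|\Hess u_s|$, the conclusion follows from \eqref{eq:smallhess} and \eqref{eq:smallgram}.
\end{proof}

\section{Constant dimension along boundaries}

In this section we prove Theorem \ref{thm:main}. Fix an integer $k\geq1$ and $\eps\in(0,1/2)$, and let $\delta$ be given by Proposition \ref{prop:w} iii). For $t\le\delta$ consider the Lipschitz function
\[
\zeta_t:=\min\{1,(2w_t/\delta-1)^+\}\,.
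\]
Proposition \ref{prop:w} iii) applies at every point where $\zeta_t<1$.

\begin{lemma}\label{lem:zeta}
For every bounded Borel set $B$ and every $g\in\mathcal T$, as $t\downarrow0$,
\[
\meas\big(B\cap\{\zeta_t\neq\chi_{A_k}\}\big)\to0\,,\qquad\int_B|\nabla g\cdot\nabla\zeta_t|\di\meas\to0\,.
\]
\end{lemma}

\begin{proof}
For a.e.\ $x\notin A_k$ we have $\zeta_t(x)=0$ for small $t$, by Proposition \ref{prop:w} ii). If $\zeta_t(x)<1$, then $\fint_{t/2}^tP_s\chi_{A_k}(x)\di s\le\eps$ by iii). These averages converge to $\chi_{A_k}$ in $L^1(B)$, which proves the first assertion. By locality, $\nabla\zeta_t=0$ a.e.\ on $\{\zeta_t=\chi_{A_k}\}$. Hence, by i), the integral is at most $C\delta^{-1}[g]\,\meas(B\cap\{\zeta_t\ne\chi_{A_k}\})^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Throughout the proof, $h\in\Lipbs(X)$ and $g\in\mathcal T$.

\smallskip
\emph{Step 1: the reference measure.} By Lemma \ref{lem:zeta},
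\[
\int_{A_k}\dive(h\nabla g)\di\meas=-\lim_{t\downarrow0}\int h\,\nabla g\cdot\nabla\zeta_t\di\meas=0\,.
\]
Thus $|\int h\chi_{A_k}\Delta g\di\meas|\le\|\nabla h\|_2\|\nabla g\|_2$. By density this holds for all $g\in D(\Delta)$, so $h\chi_{A_k}\in H^{1,2}$ by the spectral theorem. Its gradient is bounded, by locality. The Sobolev-to-Lipschitz property shows that $\chi_{A_k}$ has a continuous representative, which is constant because $X$ is connected.

As $k$ is arbitrary, $\rk$ is $\meas$-a.e.\ equal to a constant $n$, and $n\geq1$ because $X$ is not a point. A Gram determinant which vanishes a.e.\ vanishes q.e., so $\rk\le n$ q.e., and in particular $|Df|$-a.e.\ for every $f\in\BV(X)$.

It remains to prove that $|Df|(A_k)=0$ for every integer $k\le n$. By the coarea formula we may assume that $f=\chi_E$. We set
\[
\mu:=|D\chi_E|\,,\qquad\mu':=\mu\res(X\setminus A_k)\,.
\]

\smallskip
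\emph{Step 2: the boundary layer.} Let $L_s:=\{1/4<P_s\chi_E<3/4\}$ and $L^t:=\bigcup_{s\le t}L_s$. For $\varphi\in L^2$ with $|\varphi|\le1$,
\[
\Big|\int\varphi\,\Delta P_s\chi_E\di\meas\Big|=\Big|\int\nabla P_{s/2}\varphi\cdot\nabla P_{s/2}\chi_E\di\meas\Big|\le Cs^{-1/2}\mu(X)\,.
\]
Since $\int_0^t|\Delta P_s\chi_E|\di s\geq1/4$ a.e.\ on $L^t$, we deduce
\begin{equation}\label{eq:layer}
\meas(L^t)\le C\sqrt t\,\mu(X)\,.
\end{equation}
Suppose that $\zeta_t(x)<1$. We apply Lemma \ref{lem:twosides} to the functions $W_s$ of Proposition \ref{prop:w} iii). They vanish q.e.\ on $A_k$, so $W_s\mu\le\mu'$. Since $\Var_s^x\chi_E\geq3/16$ when $x\in L_s$, we obtain
\begin{equation}\label{eq:key}
\fint_{t/2}^t\chi_{L_s}(x)\di s\le C\eps\,\chi_{L^t}(x)+C\sqrt t\fint_{t/2}^tP_s\mu'(x)\di s\,.
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Let $\Theta(r):=\min\{1,(2r-1/2)^+\}$ and $f_t:=\fint_{t/2}^t\Theta(P_s\chi_E)\di s$. Then $0\le f_t\le1$ and $f_t\to\chi_E$ in $L^1$. By \eqref{eq:reverse},
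\[
|\nabla f_t|\le Ct^{-1/2}\fint_{t/2}^t\chi_{L_s}\di s\,.
\]
We write
\[
\int f_t\dive(h\nabla g)\di\meas=\int f_t\dive(\zeta_th\nabla g)\di\meas-\int(1-\zeta_t)h\,\nabla g\cdot\nabla f_t\di\meas\,.
\]
Since $\meas(A_k)=0$, the first term on the right tends to zero by Lemma \ref{lem:zeta}. By \eqref{eq:layer} and \eqref{eq:key}, the absolute value of the second one is at most
\[
C\Lip(g)\Big(\eps\|h\|_\infty\mu(X)+\fint_{t/2}^t\int P_s|h|\di\mu'\di s\Big)\,.
\]
Let $t\downarrow0$ and then $\eps\downarrow0$. In view of \eqref{eq:GG}, we find
\[
\Big|\int h\,\nabla g\cdot\nu_E\di\mu\Big|\le C\Lip(g)\int|h|\di\mu'\qquad\text{for all }h\in\Lipbs(X)\,.
\]
Therefore $|\nabla g\cdot\nu_E|\mu\le C\Lip(g)\mu'$, and so $\nabla g\cdot\nu_E=0$ $\mu$-a.e.\ on $A_k$. The gradients of the elements of $\mathcal G$ generate $L^0_\mu(TX)$, hence $\nu_E=0$ $\mu$-a.e.\ on $A_k$. As $|\nu_E|=1$, we conclude that $\mu(A_k)=0$.
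\end{proof}

\section{Blow-ups and rectifiability in finite dimension}

From now on $n<\infty$. Theorem \ref{thm:finite} will follow from Theorem \ref{thm:main} and a regularity result for the points of rank $n$.

\begin{proposition}\label{prop:regular}
Let $u\in\mathcal T^n$, $G:=G_u$ and $H:=\sum_a(|\Hess u_a|+|\Delta u_a|)$. Let $S\subset X$ be a set on which $G$ is bounded, $\inf_S\det G>0$, and
\begin{equation}\label{eq:uniform}
P_t|G-G(x)|(x)+\int_0^tP_sH^2(x)\di s\longrightarrow0\quad\text{as }t\downarrow0\,,\ \text{uniformly in }x\in S\,.
\end{equation}
Then the following hold.
\begin{itemize}
\item[i)] If $x_i\in S$ and $r_i\downarrow0$, the spaces $(X,r_i^{-1}\dist,\meas(B_{r_i}(x_i))^{-1}\meas,x_i)$ converge to $(\R^n,\dist_{eucl},\omega_n^{-1}\Leb^n,0)$. Along a subsequence, $(u-u(x_i))/r_i$ converges to an invertible linear map. In particular $S\subset\mathcal R_n$.
\item[ii)] There is $r_0>0$ such that $u$ is bi-Lipschitz on every subset of $S$ of diameter at most $r_0$.
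\end{itemize}
\end{proposition}

The main difficulty is the compactness of the rescaled spaces. The next lemma takes the place of the Bishop--Gromov inequality.

\begin{lemma}\label{lem:spread}
For all $x\in X$ and $t\le1$ it holds $\iint\dist(y,z)\di\hk_t^x(y)\di\hk_t^x(z)\le C\sqrt{nt}$.
\end{lemma}

\begin{proof}
Let $E_1,\dots,E_l$ be disjoint Borel sets of diameter at most $\eta$. Choose $y_i\in E_i$ and put $\varphi_i:=(R-\dist(\cdot,y_i))^+$. The trace of a tensor is at most $\sqrt n$ times its norm. Hence \eqref{eq:cov} and Lemma \ref{lem:tensor} give
\[
\sum_i\Cov_t^x(\chi_{E_i},\varphi_i)\le C\sqrt n\int_0^t\frac{\di s}{\sqrt{t-s}}\le C\sqrt{nt}\,.
\]
The left-hand side is at least $\int_{\bigcup_iE_i}\int_X\min\{\dist(y,z),R\}\di\hk_t^x(z)\di\hk_t^x(y)-2\eta$. Let $\bigcup_iE_i$ exhaust $X$, and then let $\eta\downarrow0$ and $R\uparrow\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
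Here constants may depend on $n$, $u$ and $S$. The point $x$ belongs to $S$, and $t$ and $r$ are small, uniformly in $x$.

\smallskip
\emph{Step 1: the heat kernel stays close to its pole.} We claim that
\begin{equation}\label{eq:displacement}
\int\dist(x,y)\di\hk_t^x(y)\le C\sqrt t\,.
\end{equation}
Let $\varphi\in\Lipbs(X)$ be $1$-Lipschitz, and let $v_s:=P_s\varphi$. Since the tangent module has dimension $n$, Cramer's rule gives
\[
\det G\,\nabla v_s=\sum_{a,b}(\operatorname{adj}G)_{ab}\,(\nabla v_s\cdot\nabla u_a)\nabla u_b\qquad\meas\text{-a.e.},
\]
both sides being zero where $\det G=0$. The coefficients belong to $H^{1,2}\cap L^\infty$. Taking the divergence, we obtain
\begin{equation}\label{eq:lap}
\det G\,|\Delta v_s|\le C(|\Hess v_s|+H)\,.
\end{equation}
By \eqref{eq:bochner} we have $\int_0^TP_{T-s}|\Hess v_s|^2(x)\di s\le C$. Integrating in $T\in(0,5t)$ and using \eqref{eq:uniform}, we find $\tau\in[t,2t]$ such that
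\[
\int_0^{3t}P_\tau\big(|\Hess v_s|^2+H^2\big)(x)\di s\le C\,.
\]
Let $\Omega:=\{\det G\geq\frac12\inf_S\det G\}$. Since $\partial_sv_s=\Delta v_s$, estimate \eqref{eq:lap} and the Cauchy--Schwarz inequality give $P_\tau(\chi_\Omega|v_s-\varphi|)(x)\le C\sqrt t$ for $s\le3t$. Moreover, $\hk_\tau^x(\Omega)\geq1/2$ by \eqref{eq:uniform}, and $\Var_\tau^x(v_s-\varphi)\le Ct$ by \eqref{eq:poincare}. It follows that
\[
|P_{\tau+s}\varphi(x)-P_\tau\varphi(x)|\le C\sqrt t\qquad\text{for }s\le3t\,.
\]
In particular, $|P_{4t}\varphi(x)-P_{2t}\varphi(x)|\le C\sqrt t$. Summing over dyadic times gives $|P_t\varphi(x)-\varphi(x)|\le C\sqrt t$. We get \eqref{eq:displacement} by taking $\varphi=(R-\dist(x,\cdot))^+$ and letting $R\uparrow\infty$.

\smallskip
\emph{Step 2: doubling at the points of $S$.} By \eqref{eq:displacement} there is a constant $\Lambda\geq1$ such that $B:=B_{\Lambda\sqrt t}(x)$ satisfies $\hk_t^x(B)\geq1/2$. The set $B':=\{y\in B:p_t(x,y)\geq1/(4\meas(B))\}$ then satisfies $\hk_t^x(B')\geq1/4$. By the semigroup property and \eqref{eq:harnack},
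\[
p_{2t}(x,z)\geq\frac{\hk_t^z(B')}{4\meas(B)}\geq\frac{e^{-C\dist^2(x,z)/t}}{64\,\meas(B)}\qquad\text{for $\meas$-a.e.\ }z\,.
\]
Integrating over $B_{2\Lambda\sqrt t}(x)$ gives the first of the following inequalities, and the second one then follows:
\begin{equation}\label{eq:doubling}
\meas(B_{2r}(x))\le C\meas(B_r(x))\,,\qquad\frac{\meas\res B_{Rr}(x)}{\meas(B_r(x))}\le Ce^{CR^2}\hk_{r^2}^x\quad\text{for all }R>0\,.
\end{equation}

\smallskip
\emph{Step 3: compactness.} Fix a small $\eta>0$ and put $s:=\eta^4r^2$. By Lemma \ref{lem:spread}, for every $y\in X$ there is a ball $B^y$ of radius $\eta r$ with $\hk_s^y(B^y)\geq1-C\eta$. If $y\in B_{r/\eta}(x)$, then $\hk_s^x(B^y)\geq c(\eta)>0$ by \eqref{eq:harnack}. A maximal disjoint family of such balls therefore has at most $1/c(\eta)$ members. The union $V$ of the concentric balls of radius $3\eta r$ contains $B^y$ for every $y\in B_{r/\eta}(x)$. By \eqref{eq:displacement},
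\[
\hk_{r^2}^x(V)\geq\int_{B_{r/\eta}(x)}\hk_s^y(B^y)\di\hk_{r^2-s}^x(y)\geq1-C\eta\,.
\]
Together with \eqref{eq:doubling}, this verifies the compactness criterion of Section \ref{sec:pmG}.

\smallskip
\emph{Step 4: identification of the limit.} Along a subsequence, the rescaled spaces converge to an $\RCD(0,\infty)$ space $Z$, and $G(x_i)$ converges to an invertible matrix. After a linear change of $u$, this matrix is $I$. The maps $u^i:=(u-u(x_i))/r_i$ are equi-Lipschitz for the rescaled distances, so we may assume that they converge to a Lipschitz map $u^\infty$. In the rescaled spaces $\|\Delta u^i\|_\infty\le Cr_i$.

It follows that $u^\infty$ is harmonic. Also $|P_tu^i-u^i|\le Ctr_i$, and therefore $P_tu^\infty=u^\infty$, by the convergence of heat kernels and the variance bound \eqref{eq:poincare}.

Given $h\in\Lipbs(Z)$, take approximations $h_i$ as in Section \ref{sec:pmG}. We have
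\[
\int|\nabla(h_iu_a^i)|^2=\int(u_a^i)^2|\nabla h_i|^2-\int h_i^2u_a^i\Delta u_a^i\,,
\]
and the same identity holds on $Z$. Hence $h_iu_a^i\to hu_a^\infty$ strongly in $H^{1,2}$. As $h$ is arbitrary, the entries of the Gram matrix of $(h_i,u_1^i,\dots,u_n^i)$ converge strongly in $L^1$ on bounded sets. They are also uniformly bounded. By \eqref{eq:uniform} and \eqref{eq:doubling}, the gradients $\nabla u_a^\infty$ are orthonormal. The full Gram determinant vanishes for every $i$, hence in the limit. Thus the $\nabla u_a^\infty$ form a basis of the tangent module of $Z$.

Write $\partial_av:=\nabla u_a^\infty\cdot\nabla v$. The inequality $|\nabla P_tf|^2\le P_t|\nabla f|^2$ on $Z$ extends to all Lipschitz functions by truncation. Apply it to $f=u_a^\infty+\lambda v$, with $v\in\Lipbs(Z)$. Equality holds at $\lambda=0$, so the first order terms in $\lambda$ agree, that is, $\partial_aP_tv=P_t\partial_av$. By density this holds on $H^{1,2}(Z)$, and so $\partial_a$ commutes with $\Delta$. Taking the divergence of $\nabla v=\sum_a\partial_av\,\nabla u_a^\infty$ gives $\Delta v=\sum_a\partial_a\partial_av$. Consequently, for $v\in D(\Delta)$ with $\Delta v\in H^{1,2}(Z)$, we have in the weak sense
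\[
\frac12\Delta|\nabla v|^2-\nabla v\cdot\nabla\Delta v=\sum_{a,b}(\partial_b\partial_av)^2\geq\frac{(\Delta v)^2}n\,.
\]
By \cite{EKS15}, $Z$ is an $\RCD(0,n)$ space. On such a space, a harmonic function with unit gradient is the coordinate of a Euclidean factor \cite[Lemma 1.21]{AnBS19}. Applying this $n$ times, we see that $u^\infty$ is an isometry onto $\R^n$ which maps the measure to a multiple of $\Leb^n$. The normalization fixes the multiple. This proves i).

\smallskip
\emph{Step 5: proof of ii).} If ii) fails, there are $x_i,y_i\in S$ with $0<r_i:=\dist(x_i,y_i)\to0$ and $|u(x_i)-u(y_i)|/r_i\to0$. By \eqref{eq:doubling} at $y_i$, for every $\eta>0$ we have $\meas(B_{\eta r_i}(y_i))\geq c(\eta)\meas(B_{r_i}(x_i))$. In a space realizing the convergence in i), the rescaled measures are tight on bounded sets. Hence the sequence $(y_i)$ is totally bounded there, and a subsequence converges to a point $y$ in the support $\R^n$ of the limit measure. Then $|y|=1$, while $y$ lies in the kernel of an invertible linear map. This is a contradiction.
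\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Fix $u\in\mathcal G^n$ and an integer $l\geq1$. By Lemma \ref{lem:quasi} there is an open set $O_l$ with $\Capa(O_l)<4^{-l}$, outside which $G=G_u$ is bounded and continuous and \eqref{eq:uniform} holds. Proposition \ref{prop:regular} applies to the closed set
\[
S_{u,l}:=\{\det G\geq1/l\}\setminus O_l\,.
\]
These countably many sets cover $\{\rk=n\}$ up to a set of zero capacity. Hence i) follows from Theorem \ref{thm:main}.

We turn to ii), and set $\mu:=|D\chi_E|$. Choose $e_l\in H^{1,2}$ with values in $[0,1]$, equal to $1$ on $O_l$, and such that $\|e_l\|^2_{H^{1,2}}\le4^{-l}$. Then $e_l\to0$ q.e. Let $h\in\Lipbs(X)$ take values in $[0,1]$, with support so small that $u$ is bi-Lipschitz on $S:=S_{u,l}\cap\operatorname{supp}h$. The function
\[
\kappa:=h\,(1-e_l)\min\{1,(\det G-1/l)^+\}\in H^{1,2}
\]
vanishes q.e.\ outside $S$. By Theorem \ref{thm:main}, countably many sets of the form $\{\kappa>0\}$ cover $\mu$-almost all of $X$. It is thus enough to treat the measure $\kappa\mu$.

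\smallskip
\emph{Rectifiability.} Let $V_a:=\kappa\sum_b(G^{-1})_{ab}\nabla u_b$. Its coefficients belong to $H^{1,2}\cap L^\infty$ and have bounded support. For $\phi\in C_c^\infty(\R^n)$ we have $V_a\cdot\nabla(\phi\circ u)=\kappa\,(\partial_a\phi)\circ u$. Integrating by parts on $X$, and on $E$ by means of \eqref{eq:GG}, we obtain the distributional identities
\begin{align}
\partial_a\,u_\#(\kappa\meas)&=u_\#(\dive V_a\,\meas)\,,\label{eq:push1}\\
\partial_a\,u_\#(\kappa\chi_E\meas)&=u_\#(\chi_E\dive V_a\,\meas)+u_\#(V_a\cdot\nu_E\,\mu)\,.\label{eq:push2}
\end{align}
The right-hand sides are finite measures. Hence $u_\#(\kappa\meas)=\theta\Leb^n$ and $u_\#(\kappa\chi_E\meas)=v\Leb^n$, with $\theta,v\in\BV(\R^n)$. By locality, $\dive V_a=0$ a.e.\ on $\{\kappa=0\}$. So the measure in \eqref{eq:push1} is absolutely continuous, and $\theta\in W^{1,1}(\R^n)$.

Since $u$ is injective on $S$, we have $v=\theta\chi_{E'}$ with $E':=u(E\cap S)$. For the same reason, the first term on the right of \eqref{eq:push2} is $\chi_{E'}\partial_a\theta\,\Leb^n$. By locality of approximate gradients, this is the absolutely continuous part of $\partial_av$. Thus the second term is its singular part.

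The Cantor part of the derivative of a $\BV$ function vanishes on the zero set of its approximate limit \cite[Proposition 3.92]{AFP00}. The functions $v$ and $\theta-v$ have opposite Cantor parts, and $\min\{v,\theta-v\}=0$. Therefore $Dv$ has no Cantor part. Its singular part is then absolutely continuous with respect to $\haus^{n-1}\res J_v$, where the jump set $J_v$ is countably $\haus^{n-1}$-rectifiable.

The vectors $V_a$ form a basis of $L^0_\mu(TX)$ on $\{\kappa>0\}$, so $(V_a\cdot\nu_E)_a\neq0$ $\mu$-a.e.\ on this set. Using injectivity once more, we get
\[
u_\#(\kappa\mu)\ll\haus^{n-1}\res J_v\,.
\]
As $u$ is bi-Lipschitz on $S$, the measure $\kappa\mu$ is absolutely continuous with respect to the restriction of $\haus^{n-1}$ to a countably $(n-1)$-rectifiable subset of $S$.

\smallskip
\emph{Blow-ups.} For $\kappa\mu$-a.e.\ $x\in S$ the following hold. First, $\kappa(x)>0$ and $\fint_{B_r(x)}|\kappa-\kappa(x)|\di\meas\to0$, by Lemma \ref{lem:quasi} and \eqref{eq:doubling}. Second, $u(x)$ belongs to $J_v$ and is a Lebesgue point of $\theta$, because $\haus^{n-1}$-a.e.\ point is a Lebesgue point of a $W^{1,1}$ function.

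Fix such a point. Since $v\in\{0,\theta\}$ a.e., the two one-sided limits of $v$ at $u(x)$ are $0$ and $\theta(u(x))$, and the latter is positive. Thus there is a half-space $\mathbb H$, with $u(x)\in\partial\mathbb H$, such that
\[
\int_{B_r(x)}\kappa\,|\chi_E-\chi_{\mathbb H}\circ u|\di\meas\le\int_{B_{Cr}(u(x))}|v-\theta\chi_{\mathbb H}|\di\Leb^n=o(r^n)\,.
\]
On the other hand, $\meas(B_r(x))\geq\int_{B_{r/C}(u(x))}\theta\di\Leb^n\geq c(x)r^n$ for small $r$, with $c(x)>0$. It follows that
\[
\fint_{B_r(x)}|\chi_E-\chi_{\mathbb H}\circ u|\di\meas\longrightarrow0\qquad\text{as }r\downarrow0\,.
\]
The blow-ups of $u$ at $x$ are invertible linear maps, by Proposition \ref{prop:regular} i). We conclude that $x\in\mathcal F_nE$.
\end{proof}

\end{document}
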